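\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bT}{{\mathbf T}}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\te}{\theta}

\begin{document}
\title[Nonconventional sums of noncommuting maps]{A strong invariance principle
for nonconventional sums of noncommuting expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sums $\sum_{n\le N}F(T_1^nx,\dots,T_\ell^nx)$, where $x$ is
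uniformly distributed and each $T_i$ is an analytic expanding circle map or the
Gauss map. Unless two of the maps contain analytically conjugate horseshoes, the
$\ell$ orbits of one point fluctuate like the orbits of $\ell$ independent
points. Namely, Birkhoff sums of different maps are approximated almost surely by
independent Brownian motions, and for distinct Lyapunov exponents the
nonconventional sum is approximated by a Brownian motion with the variance of the
product system. This covers circle maps of multiplicatively independent degrees
with arbitrary nonlinearity, and it shows that binary, decimal and continued
fraction digits satisfy a joint invariance principle with independent limits.
The main step is a rigidity theorem for joinings of actions of the affine group
attached to expanding maps.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

The probabilistic theory of nonconventional ergodic averages describes the
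fluctuations of sums $\sum_{n\le N}F(T^{q_1(n)}x,\dots,T^{q_\ell(n)}x)$. Kifer and
Varadhan \cite{KV} proved a functional central limit theorem for them. Kifer
\cite{Ki1} obtained a strong invariance principle for each of their martingale
components, and in \cite{Ki2} for the whole sum when $q_i(n)=in$. A principal
motivation of \cite{Ki1} is metric number theory, where $T$ generates either the
digits in some base or the partial quotients of the continued fraction.

These results concern iterates of one transformation. To compare different
expansions of the same number one needs the sums
\begin{equation}\label{1.1}
\Xi(N)=\sum_{n=1}^N\big(F(T_1^nx,\dots,T_\ell^nx)-\bar F\big)
\end{equation}
with maps $T_i$ which do not commute. In general even the averages $\Xi(N)/N$ can
then diverge \cite{BL}. Laws of large numbers were obtained by Berend \cite{Be}
for group endomorphisms and by Bergelson and Son \cite{BS} for interval maps of
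distinct entropies. Fluctuations can be studied by Fourier series when all maps
are linear (see, for instance, \cite{Fu}, \cite{FP}). We do not know of a limit
theorem for (\ref{1.1}) with unrelated nonlinear maps.

Distinct entropies do not remove the difficulty. If $T$ and $S$ have Lyapunov
exponents $\chi_T$ and $\chi_S$, then $T^nx$ and $S^mx$ depend on the same scale of
$x$ whenever $\chi_Tn\approx\chi_Sm$. There are enough such pairs to affect the
variance, and mixing of the individual maps says nothing about them. For
$T_i=T^i$ these are the correlations responsible for the dependent increments of
the limiting process in \cite{KV}.

We will show that such correlations can persist only if $T$ and $S$ contain
analytically conjugate horseshoes. Otherwise Birkhoff sums of different maps are
approximated by independent Brownian motions, whatever the exponents are. If the
exponents are distinct, then (\ref{1.1}) is approximated by the Brownian motion
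one would obtain from $\ell$ independent initial points. For example, the
Birkhoff sums of any two analytic expanding circle maps of degrees $2$ and $3$
are asymptotically independent.

The martingale decomposition and the blocks come from \cite{KV}, \cite{Ki1} and
\cite{PS}, except that our blocks consist of scales rather than of times. The new
part is the estimate of correlations at equal scales. Magnifying the cylinders of
a map produces an action of the affine group, a variant of the scenery flow of
\cite{BF}. Magnification was used for different independence problems in
\cite{HS}. We analyze joinings of two such actions by the polynomial drift method
which Ratner \cite{Ra1}, \cite{Ra2} introduced for horocycle flows. Here the drift
comes from the nonlinearity of the maps. The dichotomy which guarantees it is
modeled on that of Ren and Shen \cite{RS} for Weierstrass functions, and our
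oscillatory estimate is in the spirit of Kaufman \cite{Ka}.

The rigidity argument is not effective, so our error term is that of Strassen's
theorem, without the power saving of \cite{Ki1}. We also do not treat
(\ref{1.1}) for general $F$ when some exponents coincide.

\section{Preliminaries and main results}\label{sec2}

Let $P$ be the Lebesgue measure on $[0,1]$. By a \emph{circle map} of degree
$d\ge2$ we mean $Tx=\tilde Tx\bmod1$, where $\tilde T$ is real analytic on $\bbR$,
$\tilde T'>1$, $\tilde T(0)=0$ and $\tilde T(x+1)=\tilde T(x)+d$. Its inverse
branches are $h_a(x)=\tilde T^{-1}(x+a)$, $0\le a<d$. There is a unique increasing
homeomorphism $\varphi$ of $\bbR$ with $\varphi(x+1)=\varphi(x)+1$ and
$\varphi\circ\tilde T=d\varphi$. We call $T$ \emph{linearizable} if $\varphi$ is an
analytic diffeomorphism. The Gauss map has inverse branches $h_a(x)=1/(a+x)$,
$a\ge1$. A map is \emph{admissible} if it is a circle map or the Gauss map, and
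\emph{nonlinear} if it is admissible and is not a linearizable circle map.

For a word $b=b_1\dots b_n$ put $h_b=h_{b_1}\circ\dots\circ h_{b_n}$. The interval
$[b]=h_b[0,1]$ is a cylinder of depth $n$, and $C_n(x)$ is the cylinder of depth
$n$ containing $x$. An admissible map has a unique absolutely continuous invariant
probability $\mu$, with exponent $\chi=\int\ln|T'|d\mu$. Below $C,c,\ve>0$ and
$\te<1$ are constants which may change from line to line. We use the following
standard facts (see \cite{Br}, \cite{IK}). The functions $\ln|h_b'|-\ln|[b]|$ extend
holomorphically, with a common bound, to a fixed complex neighborhood of $[0,1]$.
For words of $n$ letters,
\begin{equation}\label{2.1}
|[b]|\le C\te^n,\qquad\sum_b|[b]|^{1-\ve}\le C^n.
\end{equation}
If $x$ is uniformly distributed on a cylinder of depth $s\le n$, then
\begin{equation}\label{2.2}
\|\text{density of }T^nx-\text{density of }\mu\|_\infty\le C\te^{n-s}.
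\end{equation}
Finally, for $n\le CL$,
\begin{equation}\label{2.3}
P\{|\ln|C_n(x)|+\chi n|>L^{0.55}\}\le Ce^{-L^c}.
\end{equation}

Given admissible maps $T_1,\dots,T_\ell$, put $\bT=T_1\times\dots\times T_\ell$ and
$\bar\mu=\mu_1\times\dots\times\mu_\ell$. Fix $\te_0<1$. Let $\cH$ be the space of
functions on $[0,1]^\ell$ such that $|F|\le K$ and
$|F(x)-F(y)|\le K\sum_i\te_0^{s_i}$, where $s_i$ is the number of common initial
$T_i$-digits of $x_i$ and $y_i$. The least $K$ is the norm of $F$. Every H\"older
function belongs to $\cH$ for a suitable $\te_0$, and so does every bounded
function of finitely many digits. For $F\in\cH$ with zero mean set
\[
\sigma^2(F)=\int F^2d\bar\mu+2\sum_{k\ge1}\int F\cdot F\circ\bT^kd\bar\mu .
\]

\begin{definition}\label{def}
Admissible maps $T,S$ are \emph{commensurable} if there are a closed interval
$\Delta\subset[0,1]$, an analytic diffeomorphism $t$ of $\Delta$ into $[0,1]$, and
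words $b,b',c,c'$ such that $h_b\Delta$ and $h_{b'}\Delta$ are disjoint subsets of
$\Delta$ and
\[
t\circ h_b=h^S_c\circ t,\qquad t\circ h_{b'}=h^S_{c'}\circ t\quad\text{on }\Delta .
\]
Here $h$ and $h^S$ denote the inverse branches of $T$ and $S$.
\end{definition}

\begin{theorem}\label{main}
Let $T_1,\dots,T_\ell$ be admissible and pairwise noncommensurable. Let
$F_1,\dots,F_\ell\in\cH$ satisfy $\int F_i\,d\mu_i(x_i)\equiv0$, and assume that either

{\rm(a)} each $F_i$ depends only on $x_i$, or

{\rm(b)} $\chi_1<\dots<\chi_\ell$ and each $F_i$ depends only on $x_1,\dots,x_i$.

\noindent Put $\Xi_i(N)=\sum_{n\le N}F_i(T_1^nx,\dots,T_\ell^nx)$. Then on an
extension of $([0,1],P)$ there exist \emph{independent} standard Brownian motions
$B_1,\dots,B_\ell$ such that for every $i$,
\begin{equation}\label{2.4}
\max_{n\le N}|\Xi_i(n)-\sigma(F_i)B_i(n)|=
\begin{cases}o\big(\sqrt{N\ln\ln N}\big)&\text{almost surely},\\
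o\big(\sqrt N\big)&\text{in probability}.\end{cases}
\end{equation}
\end{theorem}

Some condition on the maps is needed, as the example $T_2=T_1^2$ shows. Ours is easy to check.

\begin{proposition}\label{crit}
The Gauss map is not commensurable with any circle map. If two circle maps are
commensurable, then their degrees are multiplicatively dependent, and a periodic
orbit of one of them, possibly traversed several times, has the same multiplier
as such an orbit of the other.
\end{proposition}

Let $F\in\cH$ and $\bar F=\int Fd\bar\mu$. As in \cite{KV}, write
$F-\bar F=\sum_iF_i$ with
\begin{equation}\label{2.5}
F_i=\int F\,d\mu_{i+1}\cdots d\mu_\ell-\int F\,d\mu_i\cdots d\mu_\ell .
\end{equation}
For $i\ne i'$ the functions $F_i\circ\bT^n$ and $F_{i'}\circ\bT^m$ are orthogonal in
$L^2(\bar\mu)$, so $\sigma^2(F-\bar F)=\sum_i\sigma^2(F_i)$. Theorem \ref{main} and
Strassen's law for the Brownian motion now give the following.

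\begin{corollary}\label{cor}
Let $T_1,\dots,T_\ell$ be admissible, pairwise noncommensurable and with distinct
exponents. Let $F\in\cH$ and $\sigma=\sigma(F-\bar F)$. Then the sum (\ref{1.1}) is
approximated, in the sense of (\ref{2.4}), by $\sigma B$ with $B$ a standard
Brownian motion. In particular, it satisfies the functional central limit theorem.
Almost surely the functions $u\mapsto(2N\ln\ln N)^{-1/2}\Xi([Nu])$ on $[0,1]$ form a
relatively compact sequence, whose limit points are exactly the absolutely
continuous $f$ with $f(0)=0$ and $\int_0^1\dot f^2\le\sigma^2$.
\end{corollary}

Both results apply to the Gauss map together with multiplications by pairwise
multiplicatively independent integers. Indeed, the exponent
$\pi^2/(6\ln2)=\ln10.73\ldots$ of the Gauss map is not the logarithm of an integer.
Thus the numbers of occurrences of given blocks among the first $N$ binary digits,
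decimal digits and partial quotients of $x$ are asymptotically independent.
Corollary \ref{cor} describes the number of $n\le N$ at which all three blocks occur
together.

The proof is organized as follows. Section \ref{sec3} shows that the cylinders of a
nonlinear map carry distinct affine structures. Section \ref{sec4} contains the
rigidity theorem. In Section \ref{sec5} we use it to show that the martingales
associated with different maps are asymptotically uncorrelated, and in Section
\ref{sec6} we couple them with a Brownian motion.

\section{Normal forms and oscillatory integrals}\label{sec3}

For a finite word $b$ let $N_b=(h_b-h_b(0))/(h_b(1)-h_b(0))$. This is an increasing
diffeomorphism of $[0,1]$. If two words have the same last $n$ letters, then by
bounded distortion their maps $N$ are $O(\te^n)$-close in a complex neighborhood of
$[0,1]$. So the \emph{normal form} $N_w$ is defined, and analytic, also for words
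$w$ which are infinite to the left. Write $f\sim g$ if $f=\alpha\circ g$ with $\alpha$
affine and invertible. Then
\begin{equation}\label{3.1}
N_w\circ h_b\sim N_{wb}.
\end{equation}

For the Gauss map, $N_w(y)=(1+\gamma_w)y/(1+\gamma_wy)$, where $\gamma_w$ is the
continued fraction formed by the letters of $w$ in reverse order. For a circle map,
$N_w$ extends to an analytic function on $\bbR$ with $N_w'>0$, and it depends
continuously on $w$ locally uniformly. By (\ref{3.1}), $N_{b^\infty}$ conjugates
$h_b$ to an affine contraction. It is the Koenigs coordinate of $h_b$, which is
unique up to $\sim$. For a circle map it is a diffeomorphism of $\bbR$, since its
image is invariant under an affine expansion.

\begin{proof}[Proof of Proposition \ref{crit}]
Use the notation of Definition \ref{def}, with $S$ a circle map. The maps $h_b,h_{b'}$
have distinct fixed points in $\Delta$. The map $t$ sends them to the fixed points of
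$h^S_c,h^S_{c'}$ and preserves multipliers. Moreover,
$N^S_{c^\infty}\circ t\sim N_{b^\infty}$, and the same holds for $b',c'$.

If $T$ is the Gauss map, then $N_{b^\infty}$ and $N_{b'^\infty}$ are M\"obius maps with
distinct poles. Hence $N^S_{c'^\infty}\circ(N^S_{c^\infty})^{-1}$ is a nonaffine
M\"obius map on an interval. This is impossible for an analytic diffeomorphism of $\bbR$.

Let $T$ be a circle map. The formula $t=(h_c^S)^{-k}\circ t\circ h_b^k$ extends $t$ to
an analytic diffeomorphism of $\bbR$, and both relations persist. In the coordinates
$\varphi_T$, $\varphi_S$ the four branches are affine, and $h_b$, $h^S_c$ have slopes
$d_T^{-n}$, $d_S^{-m}$ with $n,m\ge1$. The commutator $\gamma$ of $h_b$ and $h_{b'}$ is
a nontrivial translation, and $h_b^{-1}\gamma h_b=\gamma^{d_T^n}$. Likewise
$\gamma'=t\gamma t^{-1}$ is a nontrivial translation with
$(h^S_c)^{-1}\gamma'h^S_c=\gamma'^{d_S^m}$. Hence $d_T^n=d_S^m$.
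\end{proof}

\begin{lemma}\label{sep}
For a nonlinear circle map there are $r\ge2$ and $c>0$ with the following property.
If $w,\tilde w$ end with different letters, and are infinite or sufficiently long,
then
\[
\max_{2\le i\le r}|(N_w\circ N_{\tilde w}^{-1})^{(i)}(y)|\ge c\quad\text{for all }y\in[0,1].
\]
\end{lemma}

\begin{proof}
A nonaffine analytic function has at each point a nonzero derivative of order at
least two. By compactness and continuity it therefore suffices to show that distinct
infinite words have distinct normal forms.

Identify $w=\dots w_1w_0$ with $\sum w_nd^n$ in the ring
$\bbZ_d=\prod_{p|d}\bbZ_p$. Then $N_w$ is the limit of the normalized maps
$\tilde T^{-n}(x+(w\bmod d^n))$. With $\tau_\rho=\varphi^{-1}(\varphi+\rho)$ we have
\[
N_{w+1}\sim N_w\circ\tau_1,\qquad N_{dw}\sim N_w\circ\tilde T^{-1},\qquad
\tilde T^{-1}\circ\tau_{d\rho}=\tau_\rho\circ\tilde T^{-1}.
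\]
Let $\cG$ be the set of $(\rho,v)\in\bbR\times\bbZ_d$ such that
$N_{w+v}\circ\tau_\rho\sim N_w$ for all $w$. It is a closed group containing $(1,-1)$.
By the first relation and the density of $\bbZ$ in $\bbZ_d$, it is enough to check
membership for one $w$. The other two relations, with $w=0$, then show that
$(\rho,v)\in\cG$ if and only if $(d\rho,dv)\in\cG$.

Suppose two normal forms coincide. Then $\{v:(0,v)\in\cG\}$ is a nonzero closed
subgroup of $\bbZ_d$, and hence an ideal. For some prime $p|d$ it contains $d^ke$ with
$k$ large, where $e$ is the unit of the factor $\bbZ_p$. So it contains $e$. It follows
that $(m,-m(1-e))\in\cG$ for all $m\in\bbZ$. Write $d=p^\alpha d'$ with $p\nmid d'$,
take $m=d'^{\,n+k}m'$ and divide by $d^n$. We obtain elements of $\cG$ with first
coordinate $d'^{\,k}m'p^{-\alpha n}$ and second coordinate in $d'^{\,k}(1-e)\bbZ_d$.
For each $k$ the first coordinates are dense in $\bbR$. Letting $k\to\infty$ we get
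$\bbR\times\{0\}\subset\cG$.

Thus $N_0\circ\tau_\rho\circ N_0^{-1}$ is a continuous one-parameter group of affine maps
without fixed points, that is, of translations. Hence $\varphi\sim N_0$, and the map is
linearizable.
\end{proof}

\begin{lemma}\label{osc}
Let $T$ be nonlinear, $f\in\cH$ a function of one variable and $\int fd\mu=0$. There are
$C,\delta>0$ such that for all $k\ge1$, all $\xi\in\bbR$ and all finite or infinite $w$,
\[
\Big|\int_0^1f(T^ky)e^{i\xi N_w(y)}N_w'(y)\,dy\Big|\le Ce^{-\delta k}.
\]
\end{lemma}

\begin{proof}
Consider the intervals $N_w[b]$, where $b$ has $[k/2]$ letters. Their lengths are
$O(\te^{k/2})$. By (\ref{2.2}), with a passage to the limit if $w$ is infinite, the mean of
$f\circ T^k\circ N_w^{-1}$ on each of them is $O(\te^{k/2})$. This settles the case
$|\xi|\le\te^{-k/4}$.

Let $|\xi|>\te^{-k/4}$ and $n=[\eta k]$ with $\eta$ small. Split the integral over cylinders $[b]$
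of depth $n$, and put $\rho_b=|N_w[b]|$, so that $\sum\rho_b=1$. By (\ref{3.1}) and the
Cauchy--Schwarz inequality, the square of the integral is at most
\begin{equation}\label{3.2}
C\sum_{b,b'}\rho_b\rho_{b'}\Big|\int_0^1e^{i\xi(\rho_b\Theta(y)-\rho_{b'}y)}\psi(y)\,dy\Big|,
\qquad\Theta=N_{wb}\circ N_{wb'}^{-1},
\end{equation}
where $\psi=N'_{wb}\circ N_{wb'}^{-1}$ is bounded in $C^1$. By (\ref{2.1}), for large $C_1$ the
words with $\rho_b<e^{-C_1n}$ have total weight $O(\te^n)$, and we discard them. We claim that
for large $C_2$, apart from pairs of total weight $O(\te^{n/2})$,
\begin{equation}\label{3.3}
\max_{2\le i\le r}|\Theta^{(i)}|\ge e^{-C_2n}\quad\text{on }[0,1].
\end{equation}

For a circle map, discard the pairs with the same last $[n/2]$ letters. For the others let $c$
be the longest common ending. By (\ref{3.1}), $\Theta$ is a map from Lemma \ref{sep}, restricted
to an interval of length comparable with $|[c]|$ and rescaled. So the left side of (\ref{3.3}) is at
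least a constant times $|[c]|^{r-1}$.

For the Gauss map take $r=2$. Here $|\Theta''|\asymp|\gamma_{wb}-\gamma_{wb'}|$. The point $\gamma_{wb}$
lies in the cylinder of the reversed word $b$, which has length comparable with $\rho_b$. If $C_2>C_1$
and $n$ is large, then for each $b'$ at most three of the remaining words $b$ violate (\ref{3.3}).
This proves the claim.

Under (\ref{3.3}) we can split $[0,1]$ into $O(e^{C_2n})$ intervals, on each of which one of the
derivatives is at least $\frac12e^{-C_2n}$ in absolute value. By van der Corput's lemma
(\cite{St}, Ch.~VIII) the integral in (\ref{3.2}) is at most
$Ce^{C_2n}(|\xi|e^{-(C_1+C_2)n})^{-1/r}$. This is $O(e^{-n})$ if $\eta$ is small enough.
\end{proof}

\section{Tilings and rigidity of joinings}\label{sec4}

A \emph{tile} of $T$ is a compact interval $I\subset\bbR$ with a chart $\pi_I=N^{-1}\circ\alpha$, where
$\alpha:I\to[0,1]$ is an affine bijection and $N$ lies in the closure of the set of normal forms. Tiles
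form a locally compact metrizable space. The \emph{descendant} of $I$ with word $b$ is the interval
$\pi_I^{-1}[b]$ with chart $h_b^{-1}\circ\pi_I$, and $I$ is its \emph{ancestor}.

The group $G$ of increasing affine maps of $\bbR$ acts on tiles. Let $U_s$ replace a chart $\pi$ by
$\pi(\cdot+s)$, and let $A_\tau$ replace it by $\pi(e^{-\tau}\cdot)$. Then $A_\tau U_s=U_{e^\tau s}A_\tau$.
The closed sets of tiles form a compact metrizable space in the Fell topology, on which $G$ acts
continuously. Let $\om_T$ be the set of all cylinders $[b]$ with the charts $h_b^{-1}$, and let $X_T$ be
the closure of $G\om_T$. We call the elements of $X_T$ \emph{tilings}.

The following properties of $\om_T$ pass to all tilings. A tiling contains the descendants of its tiles.
If two of its tiles overlap, then one is a descendant of the other, and if they are distinct their lengths
differ by a definite factor. Hence tiles with lengths in $[s,es]$ cover any point at most $C$ times.
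Also, distinct tiles of a tiling cannot be close, so $\sum_{I\in\om}\psi(I)$ is continuous in $\om$ for
every continuous $\psi$ with compact support.

A tiling is \emph{complete} if every bounded interval is contained in one of its tiles. In that case the
ancestors of a tile $I$ determine an infinite word $w$, and $\pi_I^{-1}\sim N_w$.

For $I\in\om$ and $\tilde I\in\tilde\om$ we call $\Theta=\pi_I^{-1}\circ\pi_{\tilde I}$ a \emph{matching}.
It carries the descendants of $\tilde I$, with their charts, to those of $I$. Consequently,
\begin{equation}\label{4.1}
\begin{gathered}
\text{if }[s-1/\eta,s+1/\eta]\subset\tilde I\text{ and }|\Theta'-1|\le\eta\text{ on this interval,}\\
\text{then }\operatorname{dist}(U_s\tilde\om,U_{\Theta(s)}\om)\to0\text{ uniformly as }\eta\to0 .
\end{gathered}
\end{equation}

Let $G$ act diagonally on $X_T\times X_S$, and put $U'_s(\om,\om')=(\om,U_s\om')$.

\begin{theorem}\label{rigid}
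Let $T$ be nonlinear, let $S$ be a nonlinear circle map, and suppose they are not commensurable. Then every
$G$-invariant probability $\nu$ on $X_T\times X_S$ which is carried by pairs of complete tilings is
invariant under all $U'_s$.
\end{theorem}

We will often use the following consequence of Poincar\'e recurrence:
\begin{equation}\label{4.2}
\text{if }c\ge0\text{ and }c\circ A_1=e\cdot c\text{ a.e., then }c\in\{0,\infty\}\text{ a.e.}
\end{equation}
Note also that, by translation invariance, almost surely no tile has $0$ as an endpoint.

We may assume that $\nu$ is $G$-ergodic. Since $A_{-\tau}U_sA_\tau$ tends to the identity as $\tau\to\infty$,
every $A$-invariant $L^2$ function is $U$-invariant. So $\nu$ is ergodic for the flow $A$. Let $\nu_z$ be the
$U$-ergodic component of $z$, and let $H_z=\{s:U'_s\nu_z=\nu_z\}$. This is a closed subgroup of $\bbR$, and
$H_{A_\tau z}=e^\tau H_z$. By (\ref{4.2}) and ergodicity, either $H_z=\bbR$ a.e., which gives the theorem, or
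$H_z=\{0\}$ a.e. We assume the latter and show that $T$ and $S$ are commensurable.

By the theorems of Birkhoff, Egorov and Luzin there are compact sets $E$, of measure arbitrarily close to one,
with the following properties. For $z\in E$ both tilings are complete, $0$ is not an endpoint of a tile, and
$H_z=\{0\}$. The map $z\mapsto\nu_z$ is continuous on $E$. The forward and backward $U$-averages of each continuous
function converge uniformly on $E$ to its $\nu_z$-integral.

\subsection*{The drift}
Let $z_k=(\om_k,\om_k')$ and $\tilde z_k=(\tilde\om_k,\tilde\om'_k)$ be points of $E$ converging to the same point
$z=(\om,\om')$. Fix a tile $J\in\om'$ containing $0$. It is the limit of tiles $J_k\in\om'_k$ and
$\tilde J_k\in\tilde\om'_k$. The same holds for each ancestor of $J$, so the words of $J_k$ and $\tilde J_k$ have a
common ending whose length tends to infinity.

Deleting the longest common ending gives ancestors $J_k^*$ and $\tilde J_k^*$. Let $\rho_k=|\tilde J_k^*|$, and let
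$\Lambda_k$ be the matching of these ancestors. It extends the matching of $J_k$ and $\tilde J_k$. Hence
$\rho_k\to\infty$, $\Lambda_k(0)\to0$, $\Lambda_k'(0)\to1$ and $|J_k^*|\asymp\rho_k$. By Lemma \ref{sep},
\begin{equation}\label{4.3}
|\Lambda_k^{(i)}|\le C\rho_k^{1-i}\quad(2\le i\le r+1),\qquad
\max_{2\le i\le r}\rho_k^{i-1}|\Lambda_k^{(i)}(0)|\ge c .
\end{equation}
If the two words coincide, put $\rho_k=\infty$. Then the matchings of all ancestors form one affine map
$\Lambda_k$ of $\bbR$, which carries $\tilde\om'_k$ to $\om'_k$.

\begin{lemma}\label{drift}
{\rm(i)} If $\tilde\om_k=\om_k$, then $\tilde\om'_k$ is a translate of $\om'_k$ for all large $k$.

{\rm(ii)} Suppose there are matchings $\Theta_k$ from $\tilde\om_k$ to $\om_k$, defined on $[-\hat\rho_k,\hat\rho_k]$
with $\hat\rho_k\to\infty$, such that $\Theta_k(0)=0$, $\Theta_k'(0)=1$ and
$|\Theta_k^{(i)}|\le C\hat\rho_k^{1-i}$ for $2\le i\le r+1$. Then $\liminf\rho_k/\hat\rho_k>0$.
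\end{lemma}

\begin{proof}
In case (i) put $\Theta_k=\mathrm{id}$ and $\hat\rho_k=\infty$. If the lemma fails, then along a subsequence either
$\rho_k<\infty$ and $\rho_k/\hat\rho_k\to0$, or $\Theta_k=\mathrm{id}$ and $\Lambda_k$ is affine with slope different
from $1$.

Let $\sum_{i=0}^rp_{ki}s^i$ be the Taylor polynomial of $\Lambda_k-\Theta_k$ at $0$. All its coefficients tend to zero.
Define $R_k\to\infty$ by $\max_{1\le i\le r}|p_{ki}|R_k^i=1$. When $\rho_k<\infty$, (\ref{4.3}) gives
$R_k\le C\rho_k^{1-1/r}$. So for $|s|\le R_k$ the Taylor remainder is $O(R_k^{r+1}\rho_k^{-r})=O(\rho_k^{-1/r})$. In the
affine case there is no remainder.

One of the intervals $[0,R_k]$, $[-R_k,0]$ lies in the domains of both matchings. By symmetry assume it is the first.
On it $\Theta_k'\to1$ and $\Lambda_k'\to1$ uniformly. Along a further subsequence,
$(\Lambda_k-\Theta_k)(R_ky)$ converges uniformly on $[0,1]$ to a nonzero polynomial $p(y)$ with $p(0)=0$.

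Let $0<\alpha<\beta<1$. By (\ref{4.1}), uniformly for $s\in[\alpha R_k,\beta R_k]$,
\[
\operatorname{dist}\big(U_s\tilde z_k,\ U'_{p(s/R_k)}U_{\Theta_k(s)}z_k\big)\to0 .
\]
Average a continuous function $\phi$ over these $s$. On the right side, split $[\alpha,\beta]$ into short intervals on
which $p$ is almost constant, and substitute $s'=\Theta_k(s)$. Uniform convergence of averages on $E$ and continuity of
$\nu_z$ give
\[
\int\phi\,d\nu_z=\frac1{\beta-\alpha}\int_\alpha^\beta\!\int\phi\circ U'_{p(y)}\,d\nu_z\,dy .
\]
Shrinking $[\alpha,\beta]$ we get $p(y)\in H_z$ for all $y\in(0,1)$. This contradicts $H_z=\{0\}$.
\end{proof}

\subsection*{The fibers are finite}
Let $\nu^T$ be the first marginal of $\nu$, and let $\kappa_\om$ be the conditional law of $\om'$ given $\om$. By Lemma
\ref{drift}(i) and compactness, sufficiently close points of $E$ in the same fiber differ by some $U'_s$. So each fiber of
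$E$ meets finitely many $U'$-orbits. Letting $\nu(E)\to1$, we see that for a.e. $z=(\om,\om')$ the orbit
$O=\{U_s\om':s\in\bbR\}$ has $\kappa_\om(O)>0$. Therefore
\[
c(z)=\inf\{c>0:\ \kappa_\om\{U_s\om':|s|\le c\}\ge\tfrac12\kappa_\om(O)\}
\]
is finite. By (\ref{4.2}) it vanishes, and so $\kappa_\om\{\om'\}>0$.

The mass $\kappa_\om\{\om'\}$ is $G$-invariant and hence constant. Thus $\kappa_\om$ is uniform on a finite set $\Phi(\om)$ of
constant cardinality. After a change on a null set, $\Phi(g\om)=g\Phi(\om)$ for all $g\in G$ and all $\om$ in a $G$-invariant
conull set $X_0$ (\cite{Zi}, Proposition B.5).

\subsection*{The fibers do not depend on the past}
Choose $E$ so large that there is a compact $E_1\subset X_0$ with $\nu^T(E_1)>0.9$, on which $\Phi$ is continuous and
$\{\om\}\times\Phi(\om)\subset E$. Let $X_1$ be the set of $\om\in X_0$ such that $A_\tau\om\in E_1$ for a set of $\tau>0$ of
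density greater than $0.9$. It is $A$-invariant and conull. Let $X_2$ be the set of $\om\in X_0$ with $U_s\om\in X_1$ for a.e.
$s$. It is $G$-invariant and conull.

For $\om\in X_2$ and a tile $I\in\om$ with an increasing chart, let $\cC(\om,I)$ be the set of maps $\pi_J\circ\pi_I^{-1}$, where
$J\in\om'\in\Phi(\om)$ and $J$ overlaps $I$. This is a countable set of analytic maps defined on subintervals of $[0,1]$. It does
not change when an element of $G$ is applied to $(\om,I)$.

\begin{lemma}\label{common}
For any two such pairs $(\om,I)$ and $(\tilde\om,\tilde I)$, some element of $\cC(\om,I)$ coincides on an interval with some
element of $\cC(\tilde\om,\tilde I)$.
\end{lemma}

\begin{proof}
For a.e. $y\in(0,1)$ we can apply elements of $G$ to the two pairs so that $\om,\tilde\om\in X_1$,
$\pi_I(0)=\pi_{\tilde I}(0)=y$ and $\pi_I'(0)=\pi'_{\tilde I}(0)$. Let $\Theta$ be the matching of $I$ and $\tilde I$. Then
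$e^\tau\Theta(e^{-\tau}\cdot)$ is a matching from $A_\tau\tilde\om$ to $A_\tau\om$, which satisfies the conditions of Lemma
\ref{drift}(ii) with $\hat\rho\asymp e^\tau$. By (\ref{4.1}), $\operatorname{dist}(A_\tau\om,A_\tau\tilde\om)\to0$.

Take $\tau_k\to\infty$ such that $A_{\tau_k}\om$ and $A_{\tau_k}\tilde\om$ both lie in $E_1$. Fix $\om'\in\Phi(\om)$. The map $\Phi$
is uniformly continuous on $E_1$ and $\Phi(\tilde\om)$ is finite. So there is $\tilde\om'\in\Phi(\tilde\om)$ such that, along a
subsequence, the points $A_{\tau_k}(\om,\om')$ and $A_{\tau_k}(\tilde\om,\tilde\om')$ of $E$ converge to a common limit. Lemma
\ref{drift}(ii) gives $\rho_k\ge ce^{\tau_k}$.

Return to the original scale. We have found tiles of $\om'$ and $\tilde\om'$, of comparable lengths bounded from below, whose
descendants containing $0$ have the same words down to length $O(e^{-\tau_k})$. Since $S$ has finitely many branches, we can pass
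to descendants and make the lengths of these tiles lie in a fixed compact subset of $(0,\infty)$. There are only finitely many such
tiles containing $0$. So one pair $J,\tilde J$ serves for infinitely many $k$, and then $\pi_J(0)=\pi_{\tilde J}(0)$.

Thus for a.e. $y$ there are $t\in\cC(\om,I)$ and $\tilde t\in\cC(\tilde\om,\tilde I)$ with $t(y)=\tilde t(y)$. By countability, one
pair $t,\tilde t$ agrees on a set of positive measure. By analyticity it agrees on an interval.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{rigid}]
Fix $(\tilde\om,\tilde I)$. The restrictions of the elements of $\cC(\tilde\om,\tilde I)$ to closed intervals with rational endpoints
form a countable set. Every complete tiling has tiles with increasing charts. By Lemma \ref{common} there is therefore a single map
$t$, on an interval $\Delta$, such that with positive probability
\begin{equation}\label{4.4}
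\pi_J\circ\pi_I^{-1}=t\ \text{ on }\Delta\quad\text{for some }I\in\om,\ J\in\om'.
\end{equation}
By $G$-invariance and Fubini's theorem, the probability stays positive if we also require that $1\le|I|\le2$ and that $\pi_I(0)$ is an
interior point of $\Delta$.

By Poincar\'e recurrence for $A_1$, almost every point of this event has arbitrarily short tiles $I_1\ni0$ and $J_1$ satisfying (\ref{4.4}).
For short $I_1$ we have $\pi_{I_1}^{-1}=\pi_I^{-1}\circ h_b$ with $\pi_I(0)\in[b]\subset\Delta$. The tile $J_1$ has length comparable with
$|I_1|$ and contains $\pi_{I_1}^{-1}\Delta\subset J$. So $\pi_{J_1}^{-1}=\pi_J^{-1}\circ h^S_c$ for some word $c$. Applying (\ref{4.4}) to
both pairs gives $t\circ h_b=h_c^S\circ t$ on $\Delta$.

By translation invariance, for each fixed $y$ the event that some tile has $\pi_I(0)=y$ is null. Hence the construction can be carried out
at two different points of $\Delta$, and it yields two disjoint cylinders $[b]$, $[b']$. So $T$ and $S$ are commensurable, which is a
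contradiction.
\end{proof}

\section{Blocks and martingale approximation}\label{sec5}

We call a quantity \emph{negligible} if it decays faster than every power of the relevant large parameter. Put
$Y_i(n)=F_i(T_1^nx,\dots,T_\ell^nx)$. Call $x$ \emph{$L$-regular} if for every map $T_i$ and all $n\le2L/\min_i\chi_i$,
\[
|\ln|C_n(x)|+\chi_in|\le L^{0.55},\qquad\operatorname{dist}(x,\partial C_n(x))\ge e^{-L^{0.55}}|C_n(x)| .
\]
By (\ref{2.3}) the other points have negligible measure. When a map is fixed, $E_s$ denotes the conditional expectation, under $P$, given its
cylinders of depth $s$.

\begin{lemma}\label{dev}
The probability that
$|\sum_{n\in\cI}Y_i(n)|>(|\cI|^{1/2}+N^{1/10})\ln^4N$ is negligible in $N$, uniformly over sets $\cI\subset\{1,\dots,N\}$ and over functions
$F_i$ of norm at most one as in Theorem \ref{main}.
\end{lemma}

\begin{proof}
We may discard $n\le N^{1/10}$. Let $k=[\ln^2N]$, and use the cylinders of $T_i$. In case (b), if $x$ is $\chi_\ell n$-regular, then its
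$T_i$-cylinder of depth $n-k$ lies in its $T_{i'}$-cylinder of depth $n+k$ for each $i'<i$. On the former cylinder we can therefore freeze the
first $i-1$ arguments of $F_i$, with error $O(\te^k)$. In case (a) there is nothing to freeze. By (\ref{2.2}) and the H\"older condition,
\[
Y_i(n)=(E_{n+k}-E_{n-k})Y_i(n)+O(\te^k)
\]
outside a set of negligible measure. In each residue class of $n$ modulo $2k$ the main terms are bounded martingale differences. By Azuma's
inequality their sum over the class is at most $|\cI|^{1/2}\ln N$, except with negligible probability.
\end{proof}

\subsection*{Blocks of scales}
Let $L_j=j^3$ and $K_j=L_{j+1}-L_j$. Let $\cD_j$ be the partition into equal dyadic intervals of length in $(e^{-L_j}/2,e^{-L_j}]$. Put
\[
\cI_{ij}=\{n:\ L_j+2j^{7/4}<\chi_in\le L_{j+1}-2j^{7/4}\},\qquad V_{ij}=\sum_{n\in\cI_{ij}}Y_i(n),
\]
and $V_j=(V_{1j},\dots,V_{\ell j})$. Note that $L_j^{0.55}=o(j^{7/4})$. Define
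\[
G_{ik}=\int F_i\cdot F_i\circ\bT^k\,d\mu_i(x_i).
\]
In case (a) this is a constant, and in case (b) it is a function of $x_1,\dots,x_{i-1}$. Its norm is $O(\te^{-k})$, and $|G_{ik}|\le C\te^k$ by
(\ref{2.2}).

Let $Z_j$ consist of the points which are not $L_j$-regular, and of those for which
\begin{equation}\label{5.1}
\Big|\sum_{n\in\cI_{ij}}\Big(G_{ik}(T_1^nx,\dots,T^n_\ell x)-\int G_{ik}d\bar\mu\Big)\Big|>j^{3/2}
\end{equation}
for some $i$ and some $k\le\ln\ln j$. Applying Lemma \ref{dev} to the components (\ref{2.5}) of $G_{ik}$, we see that $P(Z_j)$ is negligible. Call
$D\in\cD_j$ \emph{good} if $P(Z_j|D)\le P(Z_j)^{1/2}$. The other intervals have negligible total length. We write $E_D$ for the average over $D$.

Let $D$ be good, and fix $x_D\in D\setminus Z_j$. Put $n_-=[(L_j+j^{7/4})/\chi_i]$. Regularity gives three facts.

(i) The $T_i$-cylinders of depth $n_-$ contained in $D$ cover all but a negligible fraction of $D$.

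(ii) In case (b), for $n\in\cI_{ij}$ and $i'<i$, the interval $D$ lies in one $T_{i'}$-cylinder of depth $n+j$. So in both cases
$Y_i(n)=f_n\circ T_i^n+O(\te^j)$ on $D$, where $f_n$ is obtained from $F_i$ by freezing $x_{i'}=T_{i'}^nx_D$ for $i'<i$. The functions $f_n$ have
bounded norms and zero $\mu_i$-means.

(iii) An interval of $\cD_{j+1}$ containing a regular point lies in one $T_i$-cylinder of depth $[(L_{j+1}-j^{7/4})/\chi_i]$. So if it is contained
in $D$, the oscillation of $V_{ij}$ on it is negligible.

By (i) and (\ref{2.2}), for any $f,f'$ of bounded norm and $n\le n'$ in $\cI_{ij}$,
\begin{equation}\label{5.2}
E_D\big(f\circ T_i^n\cdot f'\circ T_i^{n'}\big)=\int f\cdot f'\circ T_i^{n'-n}d\mu_i+\text{negligible}.
\end{equation}
In particular $E_DV_j$ is negligible. Define the martingale differences
\[
M_j=E(V_j|\cD_{j+1})-E(V_j|\cD_j).
\]
By (iii), $E_D|V_j-M_j|^2$ is negligible for good $D$, and hence so is $E|V_j-M_j|^2$. By (ii), (\ref{5.2}) and the failure of (\ref{5.1}) at $x_D$,
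\begin{equation}\label{5.3}
E_DV_{ij}^2=\sum_{n\in\cI_{ij}}\Big(G_{i0}+2\sum_{k\ge1}G_{ik}\Big)(T_1^nx_D,\dots,T_\ell^nx_D)+O(1)
=K_j\Big(\frac{\sigma^2(F_i)}{\chi_i}+o(1)\Big),
\end{equation}
uniformly over good $D$. It remains to estimate the covariances of different components.

\begin{proposition}\label{decor}
Let $i\ne i'$, $T=T_i$ and $S=T_{i'}$. Put $V=\sum_{n\in\cI_{ij}}f_n\circ T^n$ and $V'=\sum_{m\in\cI_{i'j}}g_m\circ S^m$. Then
$E_D(VV')=o(K_j)$, uniformly over good $D\in\cD_j$ and over functions $f_n,g_m$ of norm at most one and zero mean.
\end{proposition}

\begin{proof}
Write $K=K_j$ and $L=L_j$. It is enough to prove the estimate along an arbitrary sequence of good intervals and functions, and we may pass to
subsequences.

\emph{Reduction to fixed functions.} By (\ref{5.2}), $E_DV^2\le CK$. If moreover $\|f_n\|_{L^2}\le\eta$ for all $n$, then the correlations at lag $k$ are
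at most $C\min(\eta^2,\te^k)$, and $E_DV^2\le C\eta K+o(1)$. The unit ball of $\cH$ is totally bounded in $L^2$. So, by the Cauchy--Schwarz inequality,
we may assume that $f_n$ and $g_m$ are taken from fixed finite sets. For a circle map these sets can be chosen to consist of functions of finitely
many digits. Splitting the sums, we may assume that $f_n=f$ and $g_m=g$, with $n,m$ ranging over arbitrary subsets of the blocks.

\emph{Truncation for a nonlinear map.} Let $T$ be nonlinear, and fix $k$. For a tile $I$ let $u_I$ vanish off $I$, and on $I$ let it be the conditional
expectation of $f\circ T^k\circ\pi_I$ given the descendants of generation $2k$, minus its mean over $I$. It is bounded, has zero integral, and depends
continuously on $I$ in $L^2(\bbR)$. If $I$ is a cylinder of depth $n-k$, then $u_I=(E_{n+k}-E_{n-k})(f\circ T^n)$ on $I$.

We have $|(E_{s+1}-E_s)(f\circ T^n)|\le C\te^{|s-n|}$. For each fixed value of $s-n$ these differences are orthogonal on every cylinder of depth
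$n_-\le s$. Together with (i) this gives
\begin{equation}\label{5.4}
E_D\Big(V-\sum_Iu_I\Big)^2\le C\te^kK+o(1).
\end{equation}
Here $I$ runs over the cylinders of the relevant depths $n-k$ which are contained in $D$. Their total length is at most $CK|D|$.

If $I$ is a cylinder or a tile of a complete tiling, then Lemma \ref{osc} gives
\begin{equation}\label{5.5}
\sup_\xi|\hat u_I(\xi)|\le Ce^{-\delta k}|I| ,
\end{equation}
because $u_I=f\circ T^k\circ\pi_I+O(\te^k)$ on $I$. By (\ref{2.1}), the descendants $I'$ of generation $2k$ satisfy
\begin{equation}\label{5.6}
\sum_{I'}\min(|I'|,s|I|)\le C^ks^\ve|I|\quad\text{for all }s>0 .
\end{equation}
If $S$ is nonlinear, define $v_J$ in the same way from $g$ and the tiles $J$ of $S$.

\emph{Reduction for a linearizable map.} Let $T$ be linearizable, of degree $d$. In the coordinate $\varphi$ the function $f$ is a step function, so its
Fourier coefficients are $O(1/|h|)$. The part of its Fourier series with $|h|>H$ has $\mu$-correlations $O(d^{-k}/H)$ at lag $k$. On a cylinder of depth
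$n_-$ the measures $P$ and $\mu$ are comparable, and under $\mu$ the sequence $T^nx$, $n\ge n_-$, is stationary. So this part contributes at most
$CK/H+o(1)$ to the squared norm of $V$. We may therefore assume that $f=e^{2\pi ih\varphi}$ with $h\ne0$.

Since $d^n|D|^2\le e^{K-L}$, the function $f\circ T^n$ equals on $D$, up to a negligible error, a constant of modulus one times $e^{i\xi_nx}$, where
$\xi_n=2\pi hd^n\varphi'(x_D)$.

\emph{Case 1: both maps are linearizable.} Their degrees are multiplicatively independent, since otherwise $t=\varphi_S^{-1}\circ\varphi_T$ would make them
commensurable. Let $\xi'_m$ be the frequencies for $S$. We have $|\xi_n||D|\ge ce^{j^{7/4}}$. So for fixed $\eta>0$ the pairs with
$|\xi_n+\xi'_m|\ge\eta|\xi_n|$ contribute a negligible amount.

For small $\eta$ each $n$ belongs to at most one other pair. It does so only if $n\ln d_T/\ln d_S$ lies, modulo $1$, in an arc of length $O(\eta)$
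which does not depend on $n$. By uniform equidistribution of an irrational rotation, there are at most $C\eta K+o(K)$ such $n$. Now let $\eta\to0$.

\emph{Case 2: $T$ is linearizable and $S$ is nonlinear.} The function $v_J$ has zero integral and is constant on the descendants of generation $2k$. By
(\ref{5.5}) and (\ref{5.6}),
\[
|\hat v_J(\xi)|\le C|J|\min\big(|\xi||J|,\ e^{-\delta k},\ C^k(|\xi||J|)^{-\ve}\big).
\]
The $\xi_n$ form a geometric progression, so $\sum_n|\hat v_J(-\xi_n)|\le Cke^{-\delta k}|J|$. Summing over $J$ and using (\ref{5.4}) we obtain
$|E_DVV'|\le CK(\te^{k/2}+ke^{-\delta k})+o(K)$. Now let $k\to\infty$.

\emph{Case 3: both maps are nonlinear.} The Gauss map is commensurable with itself, so we may assume that $S$ is a circle map. By (\ref{5.4}) we have to
estimate $\sum_{I,J}|\langle u_I,v_J\rangle|$, with the scalar product of $L^2(\bbR)$.

Fix $J$, and consider the tiles $I$ with $e^{-q-1}|J|<|I|\le e^{-q}|J|$. The scalar product vanishes if $I$ lies in a descendant of $J$ of generation $2k$.
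Otherwise almost every point of $I\cap J$ is within $e^{-q}|J|$ of an endpoint of the descendant containing it. By (\ref{5.6}), these $I$ contribute at most
$C^ke^{-\ve q}|J|$. The same holds with the roles of $I$ and $J$ exchanged. Taking $l=C_3k$ with $C_3$ large, we see that the pairs with
$|\ln(|I|/|J|)|>l$ contribute at most $Ce^{-k}K|D|$.

To treat the other pairs choose continuous functions $\psi_1,\psi_2\ge0$ of integral one, supported in $(0,1)$ and $(-1,0)$ respectively. For $I=[a,a+|I|]$
put $\psi(I)=\psi_1(-a/|I|)\psi_2(\ln|I|)$. Let $\zeta$ be continuous, with $\mathbf 1_{[-l,l]}\le\zeta\le\mathbf 1_{[-l-1,l+1]}$. Define a continuous function
on $X_T\times X_S$ and a probability measure by
\[
\Psi(\om,\om')=\sum_{I\in\om,\,J\in\om'}\psi(I)\,\zeta\Big(\ln\frac{|I|}{|J|}\Big)\frac{|\langle u_I,v_J\rangle|}{|I|},
\]
\[
\nu_j=\frac1{K|D|}\int_L^{L+K}\!\!\int_D\delta_{A_\tau U_x(\om_T,\om_S)}\,dx\,d\tau .
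\]
If $I\subset D$ and $L+1\le-\ln|I|\le L+K$, then $\int_L^{L+K}\!\int_D\psi(A_\tau U_xI)\,dx\,d\tau=|I|$. All our cylinders $I$ satisfy this condition, except
some contained in $Z_j$, whose contribution is negligible compared with $|D|$. The ratio $|\langle u_I,v_J\rangle|/|I|$ is $G$-invariant. Hence the remaining
pairs contribute at most $K|D|(\int\Psi d\nu_j+o(1))$.

Pass to a subsequence such that $\nu_j\to\nu$ weakly. Since $K\to\infty$, the limit is $A$-invariant. It is $U$-invariant because
$U_sA_\tau U_x=A_\tau U_{x+e^{-\tau}s}$, and $e^{-\tau}=o(|D|)$ outside a vanishing proportion of the values of $\tau$.

Next we check completeness. By bounded distortion and (\ref{2.1}), the mean of $(\ln(|C_n|/|C_{n+1}|)-q)^+$ on any cylinder of depth $n$ is $O(e^{-\ve q})$.
Sum this over the $O(K)$ depths which occur at regular points. Using (i), we find that the closed event ``some tile containing $0$ has length in $[e^{-q},1]$''
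has $\nu_j$-probability at least $1-Ce^{-\ve q}-o(1)$, for each of the two tilings. So its $\nu$-probability is at least $1-Ce^{-\ve q}$. By $A$-invariance,
$0$ lies $\nu$-a.s. in arbitrarily long tiles. Their union is an interval with $0$ in its interior. By (\ref{4.2}), applied to the distances from $0$ to its
endpoints, it is $\bbR$. Thus both tilings are $\nu$-a.s. complete, and Theorem \ref{rigid} shows that $\nu$ is $U'$-invariant.

Suppose that $|I|\le|J|$. By Plancherel's theorem and (\ref{5.5}), the function $s\mapsto\langle u_I,v_J(\cdot+s)\rangle$ has $L^2$ norm at most
$Ce^{-\delta k}|I||J|^{1/2}$. It is supported in an interval of length $2|J|$. Hence
\[
\int|\langle u_I,v_J(\cdot+s)\rangle|\,ds\le Ce^{-\delta k}|I||J| ,
\]
and by symmetry this also holds when $|J|\le|I|$. In a tiling only $O(1)$ tiles have $\psi(I)\ne0$. For each of them, the tiles $J$ with an admitted length
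cover any point $O(l)$ times. So for every pair $z$ of complete tilings,
\[
\limsup_{R\to\infty}\frac1R\int_0^R\Psi(U'_sz)\,ds\le Cle^{-\delta k}.
\]
Since $\Psi$ is bounded and $\nu$ is $U'$-invariant, $\int\Psi d\nu\le Cle^{-\delta k}$. Altogether,
\[
|E_DVV'|\le CK(\te^{k/2}+e^{-k}+ke^{-\delta k})+o(K),
\]
with $C$ independent of $k$. Letting $k\to\infty$ completes the proof.
\end{proof}

\section{Completing the proof via a Gaussian coupling}\label{sec6}

Let $\Gamma$ be the diagonal matrix with entries $\sigma^2(F_i)/\chi_i$. By (ii), (\ref{5.3}) and Proposition \ref{decor},
\begin{equation}\label{6.1}
E_D(M_jM_j^*)=K_j(\Gamma+o(1))\quad\text{uniformly over good }D\in\cD_j .
\end{equation}
Group the blocks by setting
\[
Q_p=\sum_{p^2\le j<(p+1)^2}M_j,\qquad H_p=(p+1)^6-p^6=\sum_{p^2\le j<(p+1)^2}K_j .
\]
Let $\Omega_p$ be the event that, for some $j$ in the $p$-th group, either the interval of $\cD_j$ containing $x$ is not good or $|M_j|>j^{1.1}$. By Lemma
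\ref{dev} it has negligible probability. Call $D\in\cD_{p^2}$ \emph{very good} if $P(\Omega_p|D)\le P(\Omega_p)^{1/2}$. The other intervals have negligible total
length.

Always $|M_j|\le Cj^2$, and $j^{1.1}=o(H_p^{1/2})$ in the $p$-th group. Hence, along any sequence of very good intervals, (\ref{6.1}) and the martingale central
limit theorem (\cite{HH}, Corollary 3.1) show that the conditional law of $H_p^{-1/2}Q_p$ tends to $N(0,\Gamma)$, together with its second moments. So these laws
converge in the quadratic Wasserstein distance, uniformly over very good $D$.

Adjoin to the probability space independent uniform variables, one for each $p$. Using the $p$-th of them, construct $\hat Q_p$ so that, given $D\in\cD_{p^2}$, it
has the law $N(0,H_p\Gamma)$ and is optimally coupled with $Q_p$. Let $\cG_p$ be generated by $\cD_{p^2}$ and the earlier uniform variables. The conditional law of
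$\hat Q_p$ given $\cG_p$ is not random, so the vectors $\hat Q_p$ are independent. The differences $\xi_p=Q_p-\hat Q_p$ are martingale differences, and on very good
intervals
\[
E(|\xi_p|^2|\cG_p)\le\ve_pH_p,
\]
where $\ve_p\to0$ is a nonrandom sequence.

By Lemma \ref{dev} and the Gaussian tail bound, $P\{|\xi_p|>p^{2.6}\}$ is negligible. Let $\xi_p'$ be obtained by replacing $\xi_p$ with zero when $|\xi_p|>p^{2.6}$
or the interval is not very good, and then subtracting the conditional mean. Then $\sum_pE|\xi_p-\xi_p'|<\infty$.

For $p\le R$, the martingale $\sum\xi_p'$ has increments at most $2R^{2.6}$. Its conditional variance is bounded by a nonrandom quantity $o(R^6)$. By Doob's inequality
its maximum is $o(R^3)$ in probability. By Freedman's inequality \cite{Fr}, for every $\eta>0$ and all large $R$,
\[
P\Big\{\max_{p\le R}\Big|\sum_{q\le p}\xi'_q\Big|>\eta R^3(\ln\ln R)^{1/2}\Big\}\le(\ln R)^{-2}.
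\]
These bounds are summable along $R=2^k$. So the maximum is $o(R^3(\ln\ln R)^{1/2})$ almost surely. The same two estimates hold for the sums of $\xi_p$.

Extend the space once more to carry a Brownian motion $W=(W_1,\dots,W_\ell)$ with covariance matrix $\Gamma$, such that $W((p+1)^6)-W(p^6)=\hat Q_p$. Let
$p^6\le\chi_iN<(p+1)^6$. Almost surely $W_i(\chi_iN)-W_i(p^6)=O(p^{2.6})$, and $\sum_j|V_j-M_j|<\infty$.

The difference $\Xi_i(N)-\sum_{j<p^2}V_{ij}$ is a sum of $Y_i(n)$ over a nonrandom set of indices. This set consists of the gaps between the blocks and a part of the last
group, so it has $O(p^{11/2})$ elements. By Lemma \ref{dev} and the Borel--Cantelli lemma the difference is almost surely $O(p^{2.8})$.

Since $p^6\asymp N$, we conclude that $\Xi_i(N)-W_i(\chi_iN)$ satisfies both estimates in (\ref{2.4}). The matrix $\Gamma$ is diagonal, so the processes $W_i(\chi_i\,\cdot)$
are independent Brownian motions with variances $\sigma^2(F_i)$. Put $B_i(t)=W_i(\chi_it)/\sigma(F_i)$ if $\sigma(F_i)>0$, and otherwise let $B_i$ be an additional independent
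Brownian motion. This completes the proof of Theorem \ref{main}. \qed

\end{document}
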